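\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\inrad}{\operatorname{inrad}}
\newcommand{\real}{\operatorname{Re}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ee}{\epsilon}
\newcommand{\bd}{\partial}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}
\title[The optimal exponent for LERW and SLE$_2$]{The optimal exponent in the convergence of loop-erased random walk to SLE$_2$}
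\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We couple loop-erased random walk on the square lattice of mesh $1/n$ with radial SLE$_2$ so that the two entire curves stay within distance $n^{-1+\ee}$ of each other, outside an event of polynomially small probability. The estimate is uniform over simply connected domains, and the exponent $1$ cannot be improved in any of them. The construction also controls the Loewner driving functions, and replaces the exponent $1/24$ of Bene\v{s}, Johansson Viklund, and Kozdron by $1/6$. The proof refines the lattice continuously and follows the uniform spanning tree by local moves.
\end{abstract}
\maketitle

\section{Introduction}

Schramm introduced SLE in~\cite{S} to describe the scaling limit of loop-erased random walk. Lawler, Schramm, and Werner~\cite{LSW} proved that this limit is radial SLE$_2$, and Schramm~\cite{SICM} then asked how fast the convergence takes place. For simple random walk and Brownian motion the answer is given by the theorem of Koml\'os, Major, and Tusn\'ady~\cite{KMT}: the paths can be kept within a logarithmic number of lattice spacings.

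The first rate for loop-erased random walk is due to Bene\v{s}, Johansson Viklund, and Kozdron~\cite{BJK}. Their main theorem couples the driving functions on a bounded time interval, with error and failure probability $n^{-1/24+\ee}$. From it they deduce a logarithmic rate for an initial piece of the curve in the Hausdorff metric. Johansson Viklund~\cite{JV} obtained the rate $n^{-1/984}$ for the curves parameterized by capacity, in $C^{1+\alpha}$ domains and up to a stopping time. Binder and Richards~\cite{BR} extended this scheme to general lattice interfaces. All these arguments pass from a martingale observable to the driving function and from there to the curve, with a loss at each step.

Here we couple the curves directly. We obtain the convergence of the whole curve with the best possible exponent, and recover the driving function afterwards.

\subsection{Statement of the main result and outline of the paper}
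Let $D\subsetneq\C$ be a simply connected domain containing $0$, let $\inrad(D)$ be the distance from $0$ to $\bd D$, and let $\psi$ map $D$ conformally onto the unit disk with $\psi(0)=0$, $\psi'(0)>0$. Run simple random walk on $n^{-1}\Z^2$ from $0$ until it meets $\bd D$, and let $\gamma^n$ be the time-reversal of its loop-erasure. Let $W_n$ be the radial driving function of $\psi(\gamma^n)$. Let $\eta$ be the curve such that $\psi(\eta)$ is the radial SLE$_2$ path driven by $e^{iB(2t)}$, where $B$ is standard Brownian motion and $e^{iB(0)}$ is uniform.

For $z,w\in D$, let $d_D(z,w)\ge|z-w|$ be the infimum of the diameters of paths joining $z$ to $w$ in $D$. For curves in the completion of $(D,d_D)$, put
\[
\rho(\gamma,\gamma')=\inf\ \sup_{0\le s\le1}d_D(\gamma(s),\gamma'(s)),
\]
where the infimum is over increasing parameterizations.

\begin{theorem}\label{main}
Let $0<a<1$ and $\ee>0$. There is $n_0=n_0(a,\ee)$ such that for $n\ge n_0$ and every simply connected $D$ with $1/2\le\inrad(D)\le1$, there is a coupling of $\gamma^n$ and $\eta$ with
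\begin{equation}\label{curves}
\PP\big(\rho(\gamma^n,\eta)>n^{-a}\big)\le n^{-(1-a)/2+\ee}.
\end{equation}
If $T>0$ and $n\ge n_1(a,\ee,T)$, the coupling can be chosen so that also
\begin{equation}\label{driving}
\PP\Big(\sup_{0\le t\le T}|W_n(t)-e^{iB(2t)}|>n^{-a/4+\ee}\Big)\le n^{-(1-a)/2+\ee}.
\end{equation}
\end{theorem}

Thus the curves converge with every exponent $a<1$. No larger exponent is possible.

\begin{proposition}\label{lower}
There is an absolute constant $C$ such that, for every $D$ as above, every coupling, and every $\kappa>0$,
$\PP(\rho(\gamma^n,\eta)\le\kappa/n)\le C(\kappa+1/n)$.
\end{proposition}

The theorem applies in particular to the grid domains $D^n$ of~\cite{BJK}. With $a=2/3$, \eqref{driving} is Theorem~1.1 of~\cite{BJK} with $1/6$ in place of $1/24$. Since $|\psi(z)-\psi(w)|\le Cd_D(z,w)^{1/2}$, the images of the curves in the disk are within $Cn^{-a/2}$ on the good event in~\eqref{curves}. Optimality is claimed only for the range $a<1$ in~\eqref{curves}, and not for the failure probability or for~\eqref{driving}.

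The proof joins $\Z^2$ to the finer lattice $\frac{1+i}2\Z^2$ by a family of weighted graphs, introduced in Section~\ref{notation}. We aim to write the logarithmic derivative of the spanning tree measure along this family as a sum of terms that can be produced by resampling small squares without changing their connectivity.

Section~\ref{resampling} gives a criterion for a term to be of this kind. It rests on a linear independence result of Kenyon and Wilson~\cite{KW}. Section~\ref{identity} contains the main new ingredient, a local identity that expresses the derivative through an almost conserved current. In Section~\ref{decomposition} we sum this identity over the domain, and in Section~\ref{coupling} we build the coupling and prove~\eqref{curves}. Section~\ref{remarks} discusses the method and proves Proposition~\ref{lower}. Section~\ref{drivingsect} proves~\eqref{driving}. Three estimates based on Wilson's algorithm are collected in Appendix~\ref{app}.

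\section{Notation and preliminaries}\label{notation}

In Sections~\ref{notation}--\ref{coupling} and the appendix we use lattice units. We write $\B(x,R)$ for the closed square with center $x$ and side $2R$. Fix a small $\ee>0$ and let $m$ be the power of two in $[n^\ee,2n^\ee)$. Unless we say otherwise, $D\subset\B(0,n^3)$ is simply connected with $\inrad(D)\ge n/2$, and $K$ is a power of two with $m^4\le K\le n$.

Constants $c,C$ may depend on $\ee$, the exponent $A$ in $m^A$ is absolute, and $n$ is large in terms of $\ee$. A quantity is \emph{negligible} if it is $O(n^{-100})$, and an event is \emph{overwhelming} if its complement has negligible probability. Negligible errors are never multiplied by more than $n^{20}$ in total.

\subsection{A family of lattices}
For $0<t<1$, the planar network $\GG_t$ has as vertices $\Z^2$ and the centers of its faces. The \emph{sides} of the faces have conductance $1-t$. The \emph{diagonals}, which join each center to its four corners, have conductance $t$. All constants are uniform in $t$.

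Let $\Box u$ be the mixed second difference of $u$ on a face. If $u$ is harmonic at the center of the face, then
\begin{equation}\label{star}
\sum_{\text{diagonals}}(\nabla_eu)^2=\frac12\sum_{\text{sides}}(\nabla_eu)^2-\frac14(\Box u)^2.
\end{equation}
Eliminating the centers therefore leaves on $\Z^2$ the Laplacian
\[
\Delta=\sigma_1+\sigma_2+\tfrac t4\sigma_1\sigma_2,
\]
where $\sigma_j$ is the second difference in direction $j$. This operator is elliptic uniformly in $t\in[0,1]$. If $u$ is harmonic inside $\B(0,R)$ and has energy at most $1$ there, the Caccioppoli and Sobolev inequalities give
\begin{equation}\label{interior}
|\nabla^\alpha u|\le C_\alpha R^{-|\alpha|}\quad\text{on }\B(0,3R/4),\quad|\alpha|\ge1.
\end{equation}
Hence for each $M$ there is a $\Delta$-harmonic polynomial $\tilde u$ of degree at most $M$, with bounded nonconstant coefficients, such that
\begin{equation}\label{taylor}
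|u(z)-\tilde u(z)|\le C_M\big((1+|z|)/R\big)^{M+1}\quad\text{on }\B(0,R/2).
\end{equation}
Indeed, the Laplacian of the Newton polynomial of $u$ has coefficients $O(R^{-M-1})$, and we can correct it using a right inverse of $\Delta$ on polynomials.

We view the walk on $\GG_t$ as a continuous curve. It is a martingale with bounded steps, whose conditional covariances are scalar and bounded below. It therefore converges to Brownian motion up to a time change, uniformly in $t$. We use three consequences.
\begin{itemize}
\item[(R1)] For $R\ge C$, a walk from $\bd\B(x,2R)$ surrounds $\B(x,R)$ before leaving $\B(x,3R)\setminus\B(x,R)$ with probability at least $c$.
\item[(R2)] Let $1\le r\le R\le Cn^3$, and let a continuum cross $\B(x,R)\setminus\B(x,r)$. A walk from $\B(x,r)$ leaves $\B(x,R)$ without meeting the continuum with probability at most $m(r/R)^{1/2}$.
\item[(R3)] Suppose the points $x_i$ lie within $s\ge m$ of $\bd D$, with at most $C$ of them in any square of side $s$. From any starting point, the expected number of squares $\B(x_i,4s)$ visited before $\bd D$ is at most $C$.
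\end{itemize}
For (R2), the invariance principle, (R1), and the Brownian Beurling estimate give the bound $C\lambda^{-1/2}$ for an annulus of fixed ratio $\lambda$ and large radius. Iterate this with $\lambda$ large. For (R3), after each such visit the walk dies with probability at least $c$ before moving a distance $Cs$.

\subsection{Spanning trees}
On a finite connected network $H$, the tree $\T$ is chosen with probability proportional to the product of its conductances $c_e$. We write $\E_H$ for the expectation and $Z(H)$ for the total weight. Conditioning on edges amounts to contracting or deleting them. See~\cite{LP} for the facts in this subsection.

A \emph{functional} is a finitely supported complex measure on the vertices with total mass zero. An oriented edge $e$ is identified with the functional $\nabla_e$. Let $\Gamma=\Gamma_H$ be the symmetric bilinear Green's form on functionals. The transfer current theorem gives, for $e\neq f$,
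\begin{equation}\label{transfer}
\PP(e\in\T)=c_e\Gamma(e,e),\quad\PP(e,f\in\T)=c_ec_f\big(\Gamma(e,e)\Gamma(f,f)-\Gamma(e,f)^2\big).
\end{equation}
If $g=\delta_v-\delta_w$ and $H/g$ is obtained by identifying $v$ and $w$, then
\begin{equation}\label{contract}
Z(H/g)=\Gamma(g,g)Z(H),\qquad\Gamma_{H/g}=\Gamma-\Gamma(\cdot,g)\Gamma(g,\cdot)/\Gamma(g,g).
\end{equation}

By the Feder--Mihail theorem, identifying vertices makes $\T$ stochastically smaller. In particular, the trees conditioned on $e\in\T$ and on $e\notin\T$ can be coupled so that they differ in two edges. Suppose that $f$ depends on $k$ edges and changes by at most $L$ when one edge changes. Revealing the edges one at a time and applying Azuma's inequality, as in~\cite{PP}, shows that
\begin{equation}\label{conc}
|f-\E f|\le CL\sqrt k\log n\quad\text{with overwhelming probability.}
\end{equation}

Let $D_t$ be the part of $\GG_t$ in $D$, where each edge leaving a vertex is stopped when it first meets $\bd D$, and $\bd D$ is wired to a single root. Expectations without a subscript refer to $D_t$. By Wilson's algorithm, the branch $\gamma$ of $\T$ from $0$ to the root is a loop-erased walk. For a function $f$ of the tree, put
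\[
\|f\|_*=\sup_F|\Cov(f,F(\gamma))|\le\E|f|,
\]
where the supremum is over $F$ with $|F(\gamma)-F(\gamma')|\le\min\{1,\rho(\gamma,\gamma')/K\}$.

\subsection{Green's functions}
Call $H$ \emph{standard} in a lattice square $b$ if it is obtained from the part of $\GG_t$ in $b$ by identifying vertices of $\bd b$ and attaching further vertices and edges to $\bd b$. Planarity is not required. Let $y_g$ be the bounded potential of a functional $g$ in the whole of $\GG_t$, and let $Y(f,g)=f(y_g)$. For functionals in $b$, put
\[
\beta=\beta_H=\Gamma_H-Y.
\]
Let $\|g\|_b$ be the norm of $g$ on the functions harmonic inside $b$, equipped with the energy norm.

\begin{lemma}\label{beta}
If $H$ is standard in $b$, then $\beta$ is harmonic inside $b$ in each variable, and $|\beta(f,g)|\le C\|f\|_b\|g\|_b$. If $H$ and $H'$ are standard in $\B(x,L)$ and $L\ge2R$, their laws for the edges in $\B(x,R)$ differ by at most $C(R/L)^2$ in total variation.
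\end{lemma}

\begin{proof}
The potentials of $g$ in $H$ and in $\GG_t$ have the same Laplacian inside $b$, which gives harmonicity. By the Riesz theorem, a real $f$ agrees on harmonic functions with the divergence $f'$ of a flow in $b$ of energy $\|f\|_b^2$. Thus $\beta(f,g)=\beta(f',g')$. By Thomson's principle, $\Gamma(f',f')$ and $Y(f',f')$ are at most $\|f\|_b^2$, and the bound follows from Cauchy--Schwarz.

Both $H$ and $H'$ dominate the wired square $\B(x,L)$. In a monotone coupling with it, the expected number of disagreements in $\B(x,R)$ is at most $CR^2L^{-2}$, by~\eqref{transfer}, \eqref{interior}, and the first part.
\end{proof}

\section{An estimate for local resampling}\label{resampling}

For $b=\B(x,R)$ with $x\in\Z^2$ and an integer $R\ge m$, put $b^+=\B(x,mR)$, and suppose $b^+\subset D$. Let $\G_b$ be generated by the edges of $\T$ not contained in $b$, together with the partition of the vertices of $\bd b^+$ into components of $\T\cap b^+$.

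Suppose that two trees lie in the same atom of $\G_b$ and that $0\notin b^+$. In the branch of the first tree, replace each maximal subpath in $b^+$ by the path of the second tree with the same endpoints. These subpaths belong to different components of $\T\cap b^+$, so the result is the branch of the second tree. Hence
\begin{equation}\label{local}
\begin{gathered}
\text{the two branches can be parameterized so that}\\
\text{they agree whenever either is outside }b^+.
\end{gathered}
\end{equation}

\begin{proposition}\label{stability}
Let $\phi$ be a function of the edges. Suppose that, for each fixed configuration outside $b$, the resulting function of the edges in $b$ satisfies $|\E_H\phi|\le\theta$ for every $H$ standard in $b$. Then
\[
\E\big|\E[\phi\mid\G_b]\big|\le(\log n)^C\theta+Cn^{-100}\|\phi\|_\infty.
\]
\end{proposition}

\begin{proof}
Condition on the edges outside $b$. Let $\mathcal F$ be the forest formed by the tree edges in $b^+$ but not in $b$. Call a component of $\mathcal F$ a \emph{node} if it meets both $\bd b$ and $\bd b^+$. By Lemma~\ref{crossings} we may assume that the number $k$ of nodes is at most $C$.

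Let $H$ be the network in $b$ with the vertices of each component of $\mathcal F$ identified. For a partition $\tau$ of the nodes, let $H^\tau$ be obtained by further identifying each block. The tree in $b$ is a spanning tree of $H^\xi$, where $\xi$ records the outside connections. It induces a noncrossing partition $\sigma$ of the nodes, and $\sigma$ is the remaining information in $\G_b$.

Let $Z_\sigma(\phi)$ be the weighted sum of $\phi$ over the spanning forests of $H$ in which every component contains a node and the nodes are partitioned by $\sigma$. Put $\langle\sigma,\tau\rangle=1$ if $\sigma$ and $\tau$ have $k+1$ blocks in total and their join has one block, and $\langle\sigma,\tau\rangle=0$ otherwise. Then
\[
\sum_\sigma\langle\sigma,\tau\rangle Z_\sigma(\phi)=Z(H^\tau)\,\E_{H^\tau}\phi.
\]
The matrix $\langle\sigma,\tau\rangle$, indexed by noncrossing partitions, is invertible~\cite[Section~2]{KW}. (It is the value at $\lambda=0$ of $\lambda^{-1}$ times the meander matrix with loop weight $\lambda$. By the formula of~\cite{DGG}, the meander determinant vanishes at $0$ to order exactly the size of the matrix.) Since $H^\tau$ is standard in $b$, we obtain
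\[
\sum_\sigma|Z_\sigma(\phi)|\le C\theta\max_\tau Z(H^\tau).
\]
It remains to show that $Z(H^\tau)\le(\log n)^CZ(H^\xi)$.

By~\eqref{contract}, it is enough that every effective resistance between two blocks lie in $[c/\log R,C\log R]$. The upper bound holds between any two vertices of the square. For the lower bound, consecutive nodes are separated by a curve crossing $b^+\setminus b$ and avoiding $\mathcal F$. These curves cut $\bd b$ into $k$ arcs. Each arc meets one node, and no component of $\mathcal F$ meets two arcs. Let $d_1$ be the distance to the arcs of a given block and $d_0$ the distance to the other arcs. The gradient of $d_0/(d_0+d_1)$ is at most $C$ divided by one plus the distance to the nearest cut point. This test function therefore has energy at most $Ck\log R$.
\end{proof}

\section{A local identity for the derivative of the tree measure}\label{identity}

A \emph{local function} is a complex function of the edges within distance $C$ of the origin that is bounded by $C$. Its translate by $x$ carries the subscript $x$. For the face with lower left corner $0$, put
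\[
Q=(1-t)\sum_{\text{diagonals}}\one_{e\in\T}-\frac t2\sum_{\text{sides}}\one_{e\in\T}.
\]
This is the contribution of the face to the derivative of the logarithm of the weight of $\T$ with respect to $\log\frac t{1-t}$. By~\eqref{star} and~\eqref{transfer}, if $H$ is standard near $0$,
\begin{equation}\label{score}
\E_HQ=\text{const}-\tfrac14t(1-t)\beta(\Box,\Box).
\end{equation}
Throughout this section $r=m^2$, $M=\lceil100/\ee\rceil$, and $N=10M$.

\begin{proposition}\label{localidentity}
There are a constant $c_0$, finitely many local functions $O$, $\Theta^\nu$, $J^h$ with $h\in\Z^2$, and functions $j(z,w)=-j(w,z)$ of the edges, defined for $z,w\in\Z^2\setminus\B(0,r/2)$ and vanishing unless $|z-w|\le C$, with the following properties.
\begin{itemize}
\item[(i)] $j(z,w)=\sum_\nu k_\nu(z,w)\Theta^\nu_z$ with $|k_\nu|\le C/|z|$. If $H$ is standard in $\B(0,R)$, then $|\E_HO|+|\E_H\Theta^\nu|\le CR^{-2}$.
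\item[(ii)] If $z\notin\B(0,r)$ and $H$ is standard in $\B(z,m)$, then $\dv j(z)=\sum_wj(z,w)$ has negligible expectation.
\item[(iii)] Let $\Phi=\sum_{z\in\B(0,r),\,w\notin\B(0,r)}j(z,w)$. The function
\[
U=Q-c_0-\sum_h(J^h_h-J^h_0)-\real(O\Phi)
\]
is bounded by $C$ and has negligible expectation whenever $H$ is standard in $\B(0,m^4)$.
\end{itemize}
\end{proposition}

We identify a difference operator $u\mapsto\sum_ha_hu(\cdot+h)$ with its symbol $\sum_ha_he^{h\cdot k}$. Its \emph{order} is the order of vanishing of the symbol at $k=0$. Transposition replaces $k$ by $-k$, and the commutator with the coordinate $x_j$ is $\bd/\bd k_j$. We have $\sigma_j=4\sinh^2(k_j/2)$ and $\Delta=\Lambda_1^2+\Lambda_2^2$, where
\begin{equation}\label{factor}
\Lambda_1=2\sinh(k_1/2)\sqrt{1+t\sigma_2/8},\qquad\Lambda_2=2\sinh(k_2/2)\sqrt{1+t\sigma_1/8}.
\end{equation}

\subsection{Green's functions as expectations}

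\begin{lemma}\label{realize}
For functionals $f,g$ with bounded coefficients on $\Z^2\cap\B(0,C)$, there is a local function $[f,g]$, bilinear in $(f,g)$, such that for every $H$ standard in $\B(0,R)$,
\[
\E_H[f,g]=\beta(f,g)+O(R^{-N}).
\]
\end{lemma}

\begin{proof}
Use only sides if $t\le1/2$ and only diagonals if $t>1/2$. Every functional is a combination of such edges, so it suffices to treat two of them, $e$ and $f$. Put $\iota_e=c_e^{-1}\one_{e\in\T}-Y(e,e)$ and $Y_z=Y(e,f+z)$. For $|z|\ge3$, \eqref{transfer} gives
\[
\E_H[\iota_e\iota_{f+z}+Y_z^2]=\beta(e,e)\beta(f+z,f+z)-\beta(e,f+z)^2-2Y_z\beta(e,f+z).
\]
By Lemma~\ref{beta} and~\eqref{interior}, on a bounded set of $z$ the factors involving $\beta$ agree with polynomials of degree less than $N$, up to $O(R^{-N})$. We may thus take $[e,f]=\sum_za(z)(\iota_e\iota_{f+z}+Y_z^2)$, provided that the finitely supported weights $a$ satisfy
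\[
\sum_za(z)P(z)=0,\qquad\sum_za(z)Y_zP(z)=-\tfrac12P(0)\qquad(\deg P<N).
\]
Such weights exist if the functions $z^\alpha$ and $z^\alpha Y_z$, where $\alpha$ is a multi-index with $|\alpha|<N$, are linearly independent on $\{|z|\ge3\}$. Since $Y_z$ is continuous on the closed parameter interval $[0,1/2]$ or $[1/2,1]$, compactness then bounds their size and support uniformly in $t$.

Suppose that $P(z)Y_z$ equals a polynomial for $|z|\ge3$, where $P\ne0$ has leading homogeneous part $P_*$. Up to a sign and a trigonometric polynomial, the Fourier transform of $Y_z$ is $\nu/\Delta$, where $\nu(k)=(e\cdot k)(f\cdot k)+O(|k|^3)$ is entire. Taking transforms and continuing analytically, we find that $P(\nabla)(\nu/\Delta)$ is entire. Its most singular term shows that $\nu P_*(\nabla\Delta)=0$ on $\{\Delta=0\}\subset\C^2$.

Near $0$, the set $\{\Lambda_1+i\Lambda_2=0\}$ is a smooth curve tangent to the line $k_2=ik_1$. On this curve, $\nu\ne0$ and $\nabla\Delta\ne0$ except at $0$. Its normal direction is thus a root of $P_*$, and so is constant. Therefore $\Delta$ vanishes on the line $k_2=ik_1$. This is false at $(2\pi,2\pi i)$.
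\end{proof}

We define $[f,g]$ near other points by translation.

\begin{lemma}\label{product}
Let $\ell$ be supported near $0$, and let $f,g$ be supported near a point of $\bd\B(0,r)$. If $H$ is standard in $\B(0,m^4)$, then
\[
\E_H\big([\ell,\ell]\,[f,g]\big)=\beta(\ell,\ell)\beta(f,g)-\Gamma(\ell,f)\Gamma(\ell,g)+O(r^{-N}).
\]
\end{lemma}

\begin{proof}
Condition on the configuration $\omega$ of the edges on which $[\ell,\ell]$ depends. By Lemma~\ref{realize}, we may replace $[f,g]$ by $\Gamma_{H_\omega}(f,g)-Y(f,g)$, where $H_\omega$ is the conditioned network. This is symmetric and bilinear, so we may assume $f=g=\delta_v-\delta_w$. By~\eqref{contract}, $\PP_H(\omega)\Gamma_{H_\omega}(g,g)=\Gamma(g,g)\PP_{H/g}(\omega)$. Applying Lemma~\ref{realize} in $H/g$ gives
\[
\E_H\big([\ell,\ell]\,\Gamma_{H_\omega}(g,g)\big)=\Gamma(g,g)\beta(\ell,\ell)-\Gamma(\ell,g)^2+O(r^{-N}).
\]
Now subtract $Y(g,g)\E_H[\ell,\ell]$.
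\end{proof}

\subsection{A discrete residue calculus}
Let $p$ be an odd difference operator whose symbol is $(\Lambda_1-i\Lambda_2)/2+O(|k|^{N+1})$, and let $q=\bar p$. These are versions of $\bd$ and $\bar\bd$. Choose even difference operators $\alpha_1,\alpha_2$ with
\[
\sum_j\alpha_j\frac{\bd p}{\bd k_j}=1+O(|k|^N),\qquad\sum_j\alpha_j\frac{\bd q}{\bd k_j}=O(|k|^N).
\]
All four can be taken to be polynomials in $\sinh k_1,\sinh k_2$ with bounded degrees and coefficients. At $k=0$ we have $(\alpha_1,\alpha_2)=(1,i)$. With $z=x_1+ix_2$, define
\[
X=\frac12\sum_j(x_j\alpha_j+\alpha_jx_j)=z+X_1,\qquad X^{-1}=\sum_{l=0}^N(-z^{-1}X_1)^lz^{-1}.
\]
Both operators are symmetric and have bounded range. The coefficients of $X^{-1}$ are $O(1/|z|)$. Each term of $X_1$ is the product of a coordinate and an operator of order at least $2$.

Consider products of difference operators and multiplications by homogeneous functions that are smooth away from $0$. A \emph{remainder} is a finite sum of such products, in each of which the degrees add up to at most $1$ and the orders to at least $N$. By the Leibniz rule, if $L\le|z|$ and $|\nabla^\alpha u|\le C_\alpha L^{-|\alpha|}$ near $z$, then a remainder applied to $u$ is $O(|z|L^{-N})$ at $z$. Modulo remainders,
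\begin{equation}\label{algebra}
\Delta=4pq,\quad[p,X]=1,\quad[q,X]=0,\quad XX^{-1}=X^{-1}X=1,\quad[q,X^{-1}]=0.
\end{equation}

Put $e_l=X^l1$ for $-1\le l\le M$. For $l\ge0$ this is a polynomial with leading term $z^l$, and $qe_l=0$, $pe_l=le_{l-1}$ hold exactly. By induction on the degree, the $e_l$ and $\bar e_l$ with $l\ge0$ span the harmonic polynomials of degree at most $M$. Solving a triangular system gives a polynomial $\pi_0$ such that $(\pi_0(p)e_l)(0)=\delta_{l0}$ for $0\le l\le M$. Define the functionals
\[
\ell_d(u)=(\pi_0(p)p^du)(0),\qquad d\ge1.
\]
Then $\ell_d(e_l)=d!\,\delta_{dl}$ and $\ell_d(\bar e_l)=0$. So for a harmonic polynomial $u$ of degree at most $M$,
\begin{equation}\label{expand}
p^du=\sum_{l\ge0}\frac{\ell_{d+l}(u)}{l!}\,e_l.
\end{equation}
Let $y=y_{\ell_1}$. Since $y$ is bounded and $-\Delta y=\ell_1$, we have $|\nabla^\alpha y|\le C_\alpha|z|^{-|\alpha|}$.

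Write $(qf)(z)=\sum_wq_{w-z}f(w)$. As $q_{-h}=-q_h$, the expression
\begin{equation}\label{flow}
q_{w-z}\big(f(w)g(z)+f(z)g(w)\big)
\end{equation}
is a flow with divergence $g\,qf+f\,qg$. Let $\Res(f,g)$ be its flux out of $\B(0,r)$. If $\chi$ is the indicator of this square and $\langle\cdot,\cdot\rangle$ is the bilinear pairing on $\Z^2$, then $\Res(f,g)=\langle g,[\chi,q]f\rangle$. For $1\le d\le M-2$, define
\[
\Phi_d(u,v)=\Res(X^{-1}p^du,\,pv).
\]

\begin{lemma}\label{residues}
Let $u,v$ be harmonic in $\B(0,m^4)$ with energy at most $1$. Up to errors $O(m^{-2M})$,
\[
\Phi_d(u,v)=\pi\,\ell_d(u)\ell_1(v),\qquad\Phi_d(u,y)+\Phi_d(y,u)=-c_d\,\ell_{d+2}(u),
\]
where $c_d=\frac14\big(\frac12+\frac{(-1)^{d-1}}{d+1}\big)\neq0$.
\end{lemma}

\begin{proof}
By~\eqref{taylor} we may assume that $u,v$ are harmonic polynomials of degree at most $M$. Every function $f$ occurring as an argument of $\Res$ below then satisfies $|\nabla^\alpha f|\le C_\alpha|z|^{M+1-|\alpha|}$ and, by~\eqref{algebra}, $qf=O(|z|^{-7M})$ for $|z|\ge r/2$. The following three identities hold up to $O(r^{-M})$.

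\emph{(a) $\Res(Lf,g)=\Res(f,L^{\mathsf T}g)$ for $L\in\{p,X,X^{-1}\}$.}
The difference is $\langle g,[[\chi,q],L]f\rangle$. It involves only values near $\bd\B(0,r)$, so we may cut off $f$ and $g$ smoothly at distance $r/4$ from this curve. Write
\[
[[\chi,q],L]=[[\chi,L],q]+[\chi,[q,L]].
\]
In the first term, $q$ acts on $f$ or, after transposition, on $g$. In the second, a remainder does.

\emph{(b) For $l\geq0$, $\Res(e_{l'},e_l)=0$ if $l'\ge0$, and $\Res(e_{-1},e_l)=\pi\delta_{l0}$.}
The first claim is the divergence theorem, and with (a) it gives the second for $l\ge1$. For $l=0$, we may replace $\chi$ by a smooth cutoff on a scale tending to infinity. Since $e_{-1}=z^{-1}+O(|z|^{-3})$, the sum converges to $-\int z^{-1}\bar\bd\chi=\pi$.

\emph{(c) $\Res(py,e_l)=-\frac14\delta_{l1}$ and $\Res(py,p^le_{-1})=0$ for $0\le l\le M$.}
The first flux is $\sum_{\B(0,r)}e_l\,qpy$. We may replace the indicator by a smooth cutoff between $r$ and $2r$. After transposing the remainder $4qp-\Delta$ onto the smooth factor, we are left with $\frac14\langle e_l,\Delta y\rangle=-\frac14\ell_1(e_l)$. In the second flux both functions are $O(1/|z|)$, so we can move the contour to infinity.

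The formula for $\Phi_d(u,v)$ follows from~\eqref{expand} and (b). The coefficient of $e_1$ in $X^{-1}p^du$ is $\ell_{d+2}(u)/2$, so (c) gives $\Phi_d(u,y)=-\ell_{d+2}(u)/8$. By (a),
\[
\Phi_d(y,u)=(-1)^{d-1}\Res(py,\,p^{d-1}X^{-1}pu).
\]
Here the coefficient of $e_1$ is $\ell_{d+2}(u)/(d+1)$, and (c) completes the proof.
\end{proof}

\subsection{Proof of Proposition~\ref{localidentity}}
Let $L_z$ and $p_z$ be the functionals $u\mapsto(X^{-1}p^du)(z)$ and $u\mapsto(pu)(z)$. Following~\eqref{flow}, put
\[
O=[\ell_1,\ell_1],\qquad j_d(z,w)=q_{w-z}\big([L_w,p_z]+[L_z,p_w]\big),
\]
where each bracket is based at the site of its second argument. We will take for $j$ a combination of the $j_d$ with bounded coefficients. Property (i) then follows from bilinearity, Lemmas~\ref{beta} and~\ref{realize}, and~\eqref{interior}.

Up to $O(m^{-N})$, the expectation of $\dv j_d(z)$ is
\[
\beta\big((qX^{-1}p^d)_z,\,p_z\big)+\beta\big(L_z,\,(qp)_z\big).
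\]
Modulo remainders, $qX^{-1}p^d=\frac14X^{-1}p^{d-1}\Delta$ and $qp=\frac14\Delta$. These functionals therefore have norm $O(|z|m^{-N})$ on the harmonic functions in $\B(z,m)$. As $|z|\le Cn^3$ in every application, and the degrees here in fact add up to at most $0$, Lemma~\ref{beta} gives (ii) with the uniform bound $O(m^{-N})$.

Let $H$ be standard in $\B(0,m^4)$, and let $\widehat\Phi_d$ be the flux of $j_d$ out of $\B(0,r)$. We have $\Gamma(\ell_1,\cdot)=y+u$, where $u=\beta(\ell_1,\cdot)$ is harmonic with bounded energy. Summing Lemma~\ref{product} along the contour gives, up to a negligible error,
\[
\E_H(O\widehat\Phi_d)=\beta(\ell_1,\ell_1)\,\beta(\Phi_d)-\Phi_d(y+u,y+u).
\]
Here $\beta(\Phi_d)$ is obtained by writing $\Phi_d$ as a sum of products of two functionals and applying $\beta$ to each pair. The form $\Phi_d-\pi\ell_d\otimes\ell_1$ has rank $O(r)$ and, by Lemma~\ref{residues}, norm $O(m^{-2M})$. Hence $\beta(\Phi_d)=\pi\beta(\ell_d,\ell_1)$ up to a negligible error. The same lemma gives $\Phi_d(u,u)=\pi\beta(\ell_1,\ell_d)\beta(\ell_1,\ell_1)$. The terms quadratic in $\beta$ cancel, and
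\begin{equation}\label{key}
\E_H(O\widehat\Phi_d)=-\Phi_d(y,y)+c_d\,\beta(\ell_1,\ell_{d+2})+O(n^{-100}).
\end{equation}
The first term on the right does not depend on $H$.

It remains to reduce~\eqref{score} to such terms. Since $\Box$ annihilates linear functions, \eqref{taylor} shows that it differs from $\sum_{l=2}^M(\kappa_l\ell_l+\bar\kappa_l\bar\ell_l)$ by a functional of negligible norm, where $\kappa_l=\Box(e_l)/l!$. For functionals $f,g$ with translates $f_h,g_h$, write $pf=\sum_ha_hf_h$, where the $a_h$ are the coefficients of $p$. Then
\[
\beta(pf,g)+\beta(f,pg)=\sum_ha_h\big(\beta(f_h,g)-\beta(f,g_{-h})\big).
\]
Up to a negligible error, this is the expectation of $\sum_h(J^h_h-J^h_0)$ with $J^h=a_h[f,g_{-h}]$.

Modulo expectations of this form, we may thus move factors of $p$ from one argument of $\beta$ to the other. For $l,l'\ge2$, this turns $\beta(\ell_l,\ell_{l'})$ into $\pm\beta(\ell_1,\ell_{l+l'-1})$. It turns $\beta(\ell_l,\bar\ell_{l'})$ into $-\beta(\ell_{l-1},p\bar\ell_{l'})$, which is negligible because $p\bar\ell_{l'}$ contains the factor $pq$. The terms $\beta(\ell_1,\ell_l)$ with $l>M$ are negligible by~\eqref{interior}.

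What is left of $\beta(\Box,\Box)$ is the real part of a combination of the $\beta(\ell_1,\ell_{d+2})$ with $1\le d\le M-2$. By~\eqref{key}, a suitable combination $j$ of the $j_d$ makes $\E_HU$ negligible. Finally, $\Phi$ is a sum of $O(r)$ terms of size $O(1/r)$, so $c_0$ and $U$ are bounded.\qed

\section{A decomposition of the derivative in the domain}\label{decomposition}

Let $\mu_\tau$ be the law of $\T$ on $D_t$, where $\tau=\log\frac t{1-t}$. Then $\bd_\tau\mu_\tau=(\Sigma-\E\Sigma)\mu_\tau$, where $\Sigma$ is $1-t$ times the number of diagonals in $\T$ minus $t$ times the number of sides.

\begin{proposition}\label{decomp}
There is a family of squares $b$, independent of $t$ and with $0\notin b^+\subset D$, such that for every $t$,
\[
\Sigma-\E\Sigma=\sum_b\varphi_b+\mathcal R,\qquad\E[\varphi_b\mid\G_b]=0,\quad|\varphi_b|\le m^2,\quad\|\mathcal R\|_*\le m^AK^{-1/2}.
\]
The family splits into $O(\log n)$ classes. In each class the centers are distinct points of a square grid of some mesh $\sigma\le K$, and $\diam b^+\le3m^5\sigma$.
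\end{proposition}

\begin{proof}
Take a Whitney decomposition of $D$ into half-open dyadic squares $P$, with center $x_P$ and side $s_P$, such that the distance from $x_P$ to $\bd D$ lies between $100s_P$ and $Cs_P$. Keep the squares with $s_P\ge m^6$, and let $I$ be the set of points of $\Z^2$ in them.

Let $\chi_P$ be a $C/s_P$-Lipschitz cutoff that equals $1$ on $\B(x_P,\lambda s_P)$ and vanishes outside $\B(x_P,(\lambda+1)s_P)$. We choose $\lambda\in\{5,15\}$ so that the transition annulus is at distance at least $4s_P$ from $0$. For $x\in P$, antisymmetry gives
\[
\Phi_x=-\sum_{z\notin\B(x,r)}\chi_P(z)\dv j_x(z)+\frac12\sum_{z,w}(\chi_P(z)-\chi_P(w))j_x(z,w).
\]
Summing Proposition~\ref{localidentity}(iii) over $I$, we obtain
\begin{equation}\label{split}
\Sigma=\text{const}+\Sigma_\bd+\sum_{x\in I}U_x+\real\sum_z\phi_z+\real\sum_P\sum_{\nu,z}V^\nu_{P,z}\Theta^\nu_z.
\end{equation}
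Here $\Sigma_\bd$ contains the edges not accounted for by $\sum_{x\in I}Q_x$ and what remains of the telescoping terms $J^h$. Further,
\[
\phi_z=-\sum_P\ \sum_{x\in P:\,z\notin\B(x,r)}\chi_P(z)\,O_x\dv j_x(z).
\]
Each $V^\nu_{P,z}$ is a combination of the $O_x$, $x\in P$, with coefficients $O(s_P^{-2})$. It vanishes unless $z$ is within distance $C$ of the transition annulus. We treat the terms of~\eqref{split} in turn.

\emph{The boundary term.} The function $\Sigma_\bd$ is a sum of bounded local terms within $Cm^6$ of $\bd D$. Grouping them into squares of side $m^6$ and using Lemma~\ref{boundary}, we get $\|\Sigma_\bd\|_*\le m^AK^{-1/2}$.

\emph{The terms $U_x$ and $\phi_z$.} Fix one of the boundedly many configurations of the edges on which the $\dv j_x(z)$ depend. Then $\phi_z$ becomes a combination of the $O_x$ with coefficients $O(|x-z|^{-1})$. For each $x$ that occurs, $|\E O_x|\le Cs_P^{-2}\le C|x-z|^{-2}$. Applying~\eqref{conc} in each dyadic annulus about $z$ shows that $|\phi_z|\le C\log^2n$ with overwhelming probability.

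Use the square $b=\B(z,m)$ for $\phi=\real\phi_z$, and $b=\B(x,m^4)$ for $\phi=U_x$. The factors $O_x$ in $\phi_z$ depend only on edges outside $b$. Propositions~\ref{localidentity} and~\ref{stability} therefore give $\E|\E[\phi\mid\G_b]|\le n^{-90}$ in both cases. Put $\phi'=\phi\one_{|\phi|\le m}$ and $\varphi_b=\phi'-\E[\phi'\mid\G_b]$. The differences $\phi-\varphi_b$ go into $\mathcal R$. So do the $O(m^{10})$ terms $\varphi_b$ with $0\in b^+$, by Lemma~\ref{origin}.

\emph{The cutoff terms.} Fix $P$, write $s=s_P$, and let $\omega$ be the configuration in $\B(x_P,2s)$, which determines the $V^\nu_{P,z}$. By~\eqref{conc}, $|V^\nu_{P,z}|\le m/s$ with overwhelming probability. Set $V^\nu_{P,z}$ to zero when this fails, and put the difference into $\mathcal R$.

Let $R=\min\{K,s/m^2\}$ and tile the plane by dyadic squares of side $R$. For each tile, let $b$ be the concentric square of side $2R$, and let $\phi_b$ be the real part of the sum of $V^\nu_{P,z}\Theta^\nu_z$ over $\nu$ and over $z$ in the tile. There are $O(s^2/R^2)$ relevant tiles. For each of them, $b^+$ avoids both $0$ and $\B(x_P,3s)$.

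Given $\omega$, the network is standard in a square of radius $s$ about each relevant $z$. Thus $|\E[\phi_b\mid\omega]|\le CmR^2/s^3$. By~\eqref{conc}, $|\phi_b|\le m^2R/s\le1$ with overwhelming probability. Let $\phi_b'$ be $\phi_b$ on this event and $0$ otherwise, and put
\[
g_b=\E[\phi_b'\mid\G_b],\qquad\varphi_b=\phi_b'-g_b.
\]
A tile is used for only boundedly many $P$, and we add the corresponding $\varphi_b$. It remains to bound $g_P=\sum_bg_b$.

By Proposition~\ref{localidentity}(i), we can apply Proposition~\ref{stability} to $\phi_b$ with $\theta=Cm/s$. Hence
\[
\|g_b\|_\infty\le m^2R/s,\qquad\E|g_b|\le m^2/s.
\]
Given $\omega$, the function $g_b$ depends only on the edges in $b^+$. If the centers of $b$ and $b'$ are at distance $L$, Lemma~\ref{beta} gives
\[
|\Cov(g_b,g_{b'}\mid\omega)|\le C\min\{1,(mR/L)^2\}\,\|g_b\|_\infty\,\E\big[|g_{b'}|\,\big|\,\omega\big].
\]
Summing over $b$ and $b'$, we find
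\[
\E\operatorname{Var}(g_P\mid\omega)\le Cm^2\log n\cdot\frac{m^2R}s\cdot\frac{s^2}{R^2}\cdot\frac{m^2}s\le\frac{m^7}R.
\]
Also $\E|\E[g_P\mid\omega]|\le Cm/s$. Therefore $\E|g_P|\le m^4R^{-1/2}$.

The function $g_P$ depends only on the edges in $\B(x_P,20s)$. By Lemma~\ref{boundary},
\[
\sum_{P:\,s_P=s}\|g_P\|_*\le m^AR^{-1/2}\min\{1,(s/K)^{1/2}\}\le m^{A+1}K^{-1/2}.
\]
Summing over the $O(\log n)$ values of $s$ completes the bound on $\mathcal R$. The classes are the squares used for $\phi_z$, those used for $U_x$, and those of each tile size.
\end{proof}

\section{The coupling and proof of~\eqref{curves}}\label{coupling}

\begin{proposition}\label{onestep}
The loop-erased walks from $0$ to $\bd D$ on $\Z^2$ and on $\frac{1+i}2\Z^2$ can be coupled so that their $\rho$-distance exceeds $m^{23}K$ with probability at most $m^AK^{-1/2}$.
\end{proposition}

\begin{proof}
The walk leaves $D$ after $O(n^6)$ steps on average. At $\tau=-100\log n$ and $\tau=100\log n$, it therefore agrees with the simple random walk on the respective lattice with probability $1-O(n^{-90})$. Divide the interval between these values into steps of length $h$, where $h$ is as small as we wish for the given $n$. We pass from $\mu_\tau$ to $\mu_{\tau+h}$ in two stages.

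First select at most one square of Proposition~\ref{decomp}, each with probability $m^2h$, independently of all earlier randomness. If $b$ is selected, resample the tree from its conditional law given $\G_b$, weighted by $1+m^{-2}\varphi_b$. The new law is
\[
\Big(1+h\sum_b\varphi_b\Big)\mu_\tau=\mu_{\tau+h}-h\mathcal R\mu_\tau+O_n(h^2).
\]

Next, by Kantorovich duality, couple the resulting branch with the branch under $\mu_{\tau+h}$ so that their distance $\rho_\tau$ satisfies
\[
\E\min\{1,\rho_\tau/K\}\le hm^AK^{-1/2}+O_n(h^2).
\]
Then sample the rest of the tree given the new branch. By Markov's inequality, $\sum_\tau\rho_\tau\le K$ outside an event of probability $m^{A+1}K^{-1/2}$.

Consider a class of squares with mesh $\sigma$. The number of sequences of $k$ centers whose successive distances add up to at most $m^6\sigma k$ is at most $Cn^6(Cm^{12})^k$. A given sequence is selected, in order, at some $k$ steps with probability at most $m^{3k}/k!$. So with overwhelming probability this happens for no class and no $k\ge m^{16}$.

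Assume that both events occur. Parameterize the successive branches consistently, using~\eqref{local} in the first stage and a parameterization with error at most $2\rho_\tau$ in the second. Fix a parameter value, and let $V$ be the sum of the $d_D$-lengths of all moves of the corresponding point.

Suppose that the point is moved $k$ times by squares of a class with mesh $\sigma$. These moves contribute at most $3m^5\sigma k$ to $V$, and the successive distances between their centers add up to at most $V+3m^5\sigma k$. Hence either $k<m^{16}$, or $m^6\sigma k\le V+3m^5\sigma k$. In both cases $3m^5\sigma k\le3m^{21}K+6V/m$. Summing over the classes gives
\[
V\le2K+C\log n\,(3m^{21}K+6V/m),
\]
and so $V\le m^{23}K$.
\end{proof}

\begin{proof}[Proof of~\eqref{curves}]
We return to the units of Theorem~\ref{main}, and take the parameter $\ee$ of Section~\ref{notation} much smaller than both $1-a$ and the $\ee$ of the theorem. Let $\gamma_j$ be the loop-erased walk on $n^{-1}(\frac{1+i}2)^j\Z^2$. Put $n_j=2^{j/2}n$, and let $m_j$ be the corresponding value of $m$.

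Rotate and rescale the $j$th lattice to $\Z^2$, and replace $D$ by the component of $0$ in its intersection with the interior of $\B(0,n_j^3)$. By (R2), this changes $\gamma_j$ and $\gamma_{j+1}$ with probability at most $Cm_j/n_j$. Apply Proposition~\ref{onestep} with $K$ within a factor of two of $n_j^{1-a}m_j^{-24}$. Gluing the couplings, we obtain all the $\gamma_j$ on one probability space, with
\[
\PP\big(\rho(\gamma_j,\gamma_{j+1})>2n_j^{-a}/m_j\big)\le m_j^An_j^{-(1-a)/2}.
\]
The probabilities are summable, so the $\gamma_j$ converge almost surely for $\rho$. Outside an event of probability $Cm_0^An^{-(1-a)/2}$, the limit is within $n^{-a}$ of $\gamma_0$.

Theorem~1.1 of~\cite{LSW} states that, in every simply connected $D\subsetneq\C$, the loop-erased walk on $\delta\Z^2$ converges in law to radial SLE$_2$ as $\delta\to0$, for the uniform distance modulo parameterization. Applied along even $j$, it identifies the limit with $\eta$.
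\end{proof}

\section{Some remarks on the method and the optimality of the rate}\label{remarks}

The following interpretation is heuristic and is not used in the proofs. The difference between the two lattices is an operator of dimension four. Seen from distance $R$, its sum over a square of side $R$ has size $R^{-2}$. A coupling that makes the two trees agree outside such squares should therefore fail somewhere along the curve unless $R$ is a fixed power of $n$.

Proposition~\ref{localidentity} avoids this by writing the perturbation as the product of the stress tensor $O$ and the flux of a conserved current. Its effect is then to move the tree with a velocity of the form $\sum_xO_x/(z-x)$. This sum is only logarithmically large, because the $O_x$ are nearly centered and concentrate.

The idea that products of stress tensors act as random changes of coordinates comes from physics; see Cardy~\cite{Cardy}. Carrying a model from one lattice to another by local moves that preserve connectivity is the method of Grimmett and Manolescu~\cite{GM} and of~\cite{DKKMO}. There the moves are exact star-triangle transformations, while here they are supplied by Proposition~\ref{stability}.

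Our argument does not decide whether the factor $n^\ee$ can be replaced by a power of $\log n$, nor what the best failure probability is. A bounded factor is necessary, as we now show.

\begin{proof}[Proof of Proposition~\ref{lower}]
Let $f=\psi^{-1}$, and let $\zeta$ be the first point of $\psi(\eta)$ on the circle of radius $1/(2nf'(0))$. By rotation invariance, $f'(0)\zeta$ is uniform on the circle of radius $1/(2n)$. By the distortion theorem, $f(\zeta)=f'(0)\zeta+O(n^{-2})$. If $\rho(\gamma^n,\eta)\le\kappa/n$, then $f(\zeta)$ lies within $\kappa/n$ of a grid line. This has probability at most $C(\kappa+1/n)$.
\end{proof}

\section{Convergence of the driving function}\label{drivingsect}

We use the units of Theorem~\ref{main}, and constants may now depend on $T$. Write $\gamma=\gamma^n$. Let $\psi_s$ be the normalized conformal map of $D\setminus\gamma[0,s]$ onto the disk, and let $t(s)$ be the capacity of $\psi(\gamma[0,s])$. Define $\hat\psi_s$ and $\hat t(s)$ in the same way for $\eta$.

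\begin{lemma}\label{creep}
With probability $1-O(1/n)$, the following holds whenever $\gamma(s)$ is a vertex or the initial point of $\gamma$, and $t(s)\le T+1$. Every connected subset of $\psi_s(\gamma(s,1])$ lying within distance $y$ of the unit circle has diameter at most $C(y+n^{-1/2})\log^3n$.
\end{lemma}

\begin{proof}
By the reversibility of loop-erased walk~\cite[Lemma~3.1]{LSW}, we may take $\gamma$ to be the loop-erasure of the reversed walk $\bar S$. With probability $1-O(1/n)$, this walk stays in $\B(0,n^2)$ and has at most $n^7$ steps. For some time $k$, the path $\gamma[0,s]$ is the loop-erasure of $\bar S[0,k]$. The rest of $\bar S$ covers $\gamma(s,1]$ and avoids $\mathcal K=\gamma[0,s]\cup D^c$.

Cut the rest of the walk into pieces. A piece starting at $z$ ends when it has moved a distance $\max\{1/n,\operatorname{dist}(z,\mathcal K)/4\}$. Group the pieces by the dyadic scale of this distance. After the start of a piece, a simple random walk hits $\mathcal K$ with probability at least $c$ before it starts $C$ more pieces of the same scale. So it makes more than $C\log^3n$ pieces without hitting $\mathcal K$ with probability at most $e^{-c\log^2n}$. Sum this bound over the starting point of $\bar S$, its length, and $k$. It follows that, with overwhelming probability, there are at most $C\log^3n$ pieces for every $s$.

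By the distortion theorem and the Beurling estimate, the image under $\psi_s$ of a piece that comes within $y$ of the circle has diameter at most $C(y+n^{-1/2})$. The lemma follows.
\end{proof}

\begin{proof}[Proof of~\eqref{driving}]
Work on the good events of~\eqref{curves} and Lemma~\ref{creep}. Parameterize the curves so that they stay within $\delta=2n^{-a}$ of each other, and consider $s$ with $t(s)\le T+3$. Let $\Omega$ be the component of $0$ in the intersection of the two slit domains. By Koebe's theorem, both $\psi_s(\Omega)$ and $\hat\psi_s(\Omega)$ contain the disk of radius $1-C\sqrt\delta$.

The Schwarz lemma now gives $|t(s)-\hat t(s)|\le C\sqrt\delta$. By~\cite[Lemma~4.3]{BJK}, the normalized map of a subdomain of the disk containing $\{|z|\le1-\theta\}$ is within $C\theta\log(1/\theta)$ of the identity on $\{|z|\le1-2\theta\}$. Comparing both maps with that of $\Omega$, we get
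\begin{equation}\label{maps}
|\psi_s(w)-\hat\psi_s(w)|\le C\sqrt\delta\log n\qquad\text{if }|\hat\psi_s(w)|\le1-C\sqrt\delta.
\end{equation}

Let $h=C_1\sqrt\delta$ with $C_1$ large. Take $s$ as in Lemma~\ref{creep}, and define $s'$ by $\hat t(s')=\hat t(s)+h$. The curve $\hat\psi_s(\eta(s,s'])$ has capacity $h$, so $|\hat\psi_s(\eta(s''))|\le e^{-h}$ for some $s''\in(s,s']$. The point $\eta(s'')$ is then at distance at least $ch^2=cC_1^2\delta$ from the boundary of its slit domain. By the distortion theorem, $w=\gamma(s'')$ satisfies $|\hat\psi_s(w)-\hat\psi_s(\eta(s''))|\le h/10$, and so~\eqref{maps} applies to $w$.

The curve $\psi_s(\gamma(s,s'])$ starts at $W_n(t(s))$ and has capacity at most $2h$. It therefore stays within $C\sqrt h$ of the circle, and by Lemma~\ref{creep} its diameter is at most $C\sqrt h\log^3n$.

The curve $\hat\psi_s(\eta(s,s'])$ starts at $e^{iB(2\hat t(s))}$. The diameter of a Loewner hull is at most a constant times the sum of the square root of its capacity and the oscillation of its driving function, and the reverse bound holds for small hulls~\cite[Lemma~2.1]{LSW}. By the modulus of continuity of $B$, this curve has diameter at most $C\sqrt h\log n$ for all $s$, with overwhelming probability.

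Combining these estimates, and using the modulus of continuity once more to replace $\hat t(s)$ by $t(s)$, we obtain
\[
|W_n(t(s))-e^{iB(2t(s))}|\le C\delta^{1/4}\log^3n.
\]
A single edge has an image of diameter $O(n^{-1/2})$. Along it, $t$ changes by $O(1/n)$ and $W_n$ by $O(n^{-1/2})$. The bound thus extends to all $t\le T$. Applying~\eqref{curves} with $\ee/2$ in place of $\ee$ proves~\eqref{driving}.
\end{proof}

\appendix
\section{Estimates from Wilson's algorithm}\label{app}

We return to the setting of Section~\ref{notation}. The first estimate is a variant of the crossing bounds of~\cite{ABNW} and~\cite{S}.

\begin{lemma}\label{crossings}
Let $b=\B(x,R)$ with $R\ge m$ and $b^+\subset D$. With overwhelming probability, the number of nodes in the proof of Proposition~\ref{stability} is at most $C$.
\end{lemma}

\begin{proof}
Put $L=m^{1/2}R$. The squares of radii $m^{-1/4}L$, $L/2$, $2L$, $m^{1/4}L$ divide $b^+\setminus b$ into annuli $\mathcal A_1,\dots,\mathcal A_5$. Start Wilson's algorithm from a net of $O(\log^4n)$ points in $\mathcal A_3$, with spacing $L/\log^2n$.

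By (R1), a further walk started within distance $1$ of $\bd\B(x,L)$ meets the resulting tree before leaving $\mathcal A_3$, except with probability $e^{-c\log^2n}$. Take a union bound over its starting point. With overwhelming probability, every node then meets a branch of the net in $\mathcal A_3$.

Given a node, take the first branch that meets it in $\mathcal A_2\cup\mathcal A_3\cup\mathcal A_4$. Followed forward, this branch leaves these three annuli, since otherwise it would end on an earlier branch in the same node. Followed backward, it reaches either its starting point in $\mathcal A_3$ or $\bd b\cup\bd b^+$. In each case it crosses some $\mathcal A_i$, $i\ne3$, within the node. It is thus enough to bound the number of disjoint crossings of one such $\mathcal A_i$ by the branches of the net.

An \emph{attempt} starts when a walk reaches the geometric middle of $\mathcal A_i$ and ends when it leaves $\mathcal A_i$. The function $\log|z-x|+|z-x|^{-1}$ is subharmonic far from $x$, so each attempt is the last one of its walk with probability at least $c/\log n$. With overwhelming probability there are at most $\log^8n$ attempts in total.

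Call an attempt \emph{free} if, when it starts, the finished branches followed by the current loop-erasure already contain a crossing, and the attempt avoids the first such crossing until it ends. By (R1), each attempt is free with conditional probability at most $m^{-c}$. Every crossing by the final branches that comes after the first and is disjoint from it requires its own free attempt. The probability of $k$ free attempts is at most $(m^{-c}\log^8n)^k$, which is negligible for a large constant $k$.
\end{proof}

\begin{lemma}\label{boundary}
Let $s$ and the points $x_i$ be as in {\rm(R3)}, and let $f_i$ depend only on the edges meeting $\B(x_i,s)$. Then
\[
\sum_i\|f_i\|_*\le m^3\min\{1,(s/K)^{1/2}\}\max_i\E|f_i|.
\]
\end{lemma}

\begin{proof}
For each $i$, fix a configuration $\omega_i$ of these edges having positive probability. It suffices to couple the branch with the branch conditioned on $\omega_i$ so that their distance $\rho_i$ satisfies
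\[
\sum_i\E\min\{1,\rho_i/K\}\le m^3\min\{1,(s/K)^{1/2}\}.
\]
Let the walks on $D_t$ and on the conditioned network agree until the first visit $\tau_i$ to $\B(x_i,2s)$, and run them independently afterwards. By (R3), $\sum_i\PP(\rho_i>0)\le C$.

Let $L_i$ be the least number of the form $2^ks$, $k\ge2$, such that both walks stay in $\B(x_i,L_i)$ after $\tau_i$. From $\bd\B(x_i,4s)$, either walk dies before returning to $\B(x_i,2s)$ with probability at least $c$. It reaches distance $l$ before dying or returning with probability at most $Cm(s/l)^{1/2}$. Hence $L_i\ge l$ has conditional probability at most $Cm(s/l)^{1/2}$, given the walk up to $\tau_i$.

The two branches agree until their first visit to $\B(x_i,L_i)$. Therefore $\rho_i\le Cl'$ unless either $L_i\ge l'$, or the walk before $\tau_i$ visits $\B(x_i,L_i)$ and then leaves $\B(x_i,l')$.

For fixed $l<l'$, consider the event that the walk visits $\B(x_i,l)$, then leaves $\B(x_i,l')$, and then visits $\B(x_i,2s)$. Group the $x_i$ into squares of side $l$, and apply (R3) at scale $l$, then (R2), then (R3) at scale $s$. This shows that the probabilities of these events add up to at most $Cm(l/l')^{1/2}$. Summing over the possible values $l$ of $L_i$,
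\[
\sum_i\PP(\rho_i>Cl')\le Cm^2(s/l')^{1/2}\log n.
\]
Integration over $l'\le K$ completes the proof.
\end{proof}

\begin{lemma}\label{origin}
Let $b=\B(x,R)$ with $R\le m^4$ and $0\in b^+$. If $\E[\varphi\mid\G_b]=0$, then $\|\varphi\|_*\le m^4K^{-1/2}\|\varphi\|_\infty$.
\end{lemma}

\begin{proof}
Let $\T'$ be a conditionally independent copy of $\T$ given $\G_b$, with branch $\gamma'$. Then $\E[\varphi F(\gamma)]=\E[\varphi(\T)(F(\gamma)-F(\gamma'))]$. Fix a vertex $v$ just outside $b^+$. By~\eqref{local}, the branches from $v$ in the two trees are within $Cm^5$ of each other.

If $0$ and $v$ are connected by tree edges inside $\B(0,l)$, their branches are within $3l$ of each other. This event is increasing. For $l\le n/10$, its probability is therefore at least its probability in the wired square $\B(0,l)$. By Wilson's algorithm and (R2), the latter is at least $1-Cm(m^5/l)^{1/2}$. Applying this to $\T$ and $\T'$ and integrating over $l$ gives $\E\min\{1,\rho(\gamma,\gamma')/K\}\le m^4K^{-1/2}$.
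\end{proof}

\end{document}
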